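\documentclass{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[capitalise]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{maintheorem}{Main Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Nb}{\mathcal{N}}
\newcommand{\Tb}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\rf}{\mathrm{ref}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Integrable harmonic fields in toroidal domains\\ of arbitrary cross-section}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

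\begin{abstract}
We study toroidal domains of $\R^3$ whose harmonic field, or vacuum magnetic field, is tangent to a complete family of nested tori. The known examples with nonzero rotational transform are given by closed formulas, which dictate their shape. We prove that the shape may instead be prescribed. Take any solid torus of revolution, of any cross-section and aspect ratio, and any foliation of it by nested tori of revolution. After an arbitrarily small smooth deformation, the harmonic field is exactly tangent to every leaf, with nowhere vanishing rotational transform and magnetic shear. The rotation number on the boundary may be any sufficiently small nonzero number. The proof is a Newton scheme which removes the magnetic islands of all rational surfaces, using harmonic Gaussian beams concentrated on complexified field lines.
\end{abstract}
\tableofcontents

\section*{Introduction}

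A stellarator confines plasma with a magnetic field which is, to a first approximation, a vacuum field. Such a field is determined by the shape of the device: a toroidal domain $\Omega\subset\R^3$ carries a unique curl free and divergence free field $B(\Omega)$ which is tangent to the boundary and has unit circulation along a toroidal loop. It is called the harmonic field of $\Omega$. For confinement, one wants its field lines to lie on nested tori, and to wind around these tori at a nonzero rate, the rotational transform.

These two requirements pull in opposite directions. In a solid torus of revolution the field lines are circles, so the symmetry has to be broken. Once it is broken, the tori with rational transform are expected to split into magnetic islands. KAM theory preserves a Cantor family of tori (see \cite{EPS} for thin tubes), but not the rational ones. When the transform varies from one torus to the next, that is, when there is magnetic shear, the rational tori are dense, and all of them have to be restored by the choice of the shape.

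Roussel \cite{Rou} pointed out that no nontrivial foliated harmonic field seemed to be known, and studied how the Poincar\'e map on the boundary depends on the domain. He proved that its shape derivative vanishes at axisymmetric domains, and asked whether the rotation number changes at second order. In the interior, Cary \cite{Car} and Hanson and Cary \cite{HC} suppressed selected islands by adjusting the vacuum field. Formal expansions around fields with closed lines were constructed in a periodic slab by Sengupta and Weitzner \cite{SW}, and expansions around axisymmetry were studied by Plunk and Helander \cite{PH}.

Exact examples appeared in 2026, shortly after the counterexamples to Grad's conjecture for equilibria with pressure \cite{GLT,Lan}. L\'opez \cite{Lop} found a vacuum field with nested tori and transform $-1$. Sengupta et al.\ \cite{Sen} found families built on confocal quadrics and elliptic functions, whose parameters control the transform and the shear. These works settle the existence question. They rely on closed formulas, however, and the geometry of the surfaces is an output of these formulas. Here we address the question that comes next in stellarator design: can exactly nested surfaces be obtained near a shape chosen in advance?

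\subsection*{General approach and main results}

We call $\Omega$ \emph{integrable} if, in smooth coordinates $(s,x)\in S^1\times D^2$ on $\bar\Omega$, the field $B(\Omega)$ is a positive multiple of
\[
\partial_s+\iota(|x|^2)\,\partial_\theta ,
\]
where $\theta$ is the polar angle of $x$. The tori $|x|=\mathrm{const}$ are the flux surfaces, $\iota$ is the rotational transform, and $\iota'$ is the shear.

\begin{maintheorem}
Let $(R,Z):D^2\to(0,\infty)\times\R$ be any smooth embedding, and set
\[
\mathcal F(s,x)=\big(R(x)\cos s,\ R(x)\sin s,\ Z(x)\big).
\]
For every neighborhood $\mathcal V$ of $\mathcal F$ in $\mathcal C^\infty(S^1\times D^2;\R^3)$ there is $\omega_0>0$ with the following property. If $0<|\omega|<\omega_0$, there is an embedding $\mathcal F_\omega\in\mathcal V$, with image $\bar\Omega$, such that
\begin{enumerate}
\item $\Omega$ is integrable, and its flux surfaces are the tori $\mathcal F_\omega(S^1\times\{|x|=r\})$, $0<r\le1$;
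\item $\iota$ and $\iota'$ vanish nowhere, and $\iota=\omega$ on $\partial\Omega$;
\item each flux surface is real analytic, and $B(\Omega)$ extends analytically across $\partial\Omega$.
\end{enumerate}
\end{maintheorem}

No thinness, convexity or up-down symmetry is assumed, and the interior surfaces are prescribed as well as the boundary. The domain $\Omega$ has no continuous Euclidean symmetry, since otherwise it would be a solid torus of revolution and all its field lines would be circles. Its boundary Poincar\'e map is smoothly conjugate to the rotation of rotation number $\omega$. Thus every small rotation number occurs near every axisymmetric torus, despite the vanishing of the shape derivative. The transform we obtain is small, as one expects close to axisymmetry, whereas it need not be small in \cite{Lop,Sen}.

The proof starts from a vacuum field whose lines are ellipses. We perturb it so that its Poincar\'e map is very close to a twist map, and remove the remaining error by a Newton scheme. At each step, we need a harmonic function whose Melnikov function has a prescribed $m$-th Fourier coefficient on each torus of transform $n/m$. This is the idea of \cite{Car,HC}, applied to all resonances. The obstacle is that a harmonic function with these data may be exponentially larger, in $m$, than the error it corrects, and a Newton scheme cannot absorb such a loss.

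We avoid the loss by measuring errors on a suitable compact set of complexified field lines. We deform the flux surfaces in the complex domain, while barely moving their real points, so that this set is touched from the outside by a family of complex null planes. Harmonic beams concentrated at the points of contact then produce arbitrary resonant data at a polynomial cost. Several classical ideas enter the construction: Whittaker's harmonic functions of a null linear form \cite{Whi}, Gaussian beams \cite{Ral}, Ingham's inequality \cite{Ing}, Moser's path method \cite{Mos} and the Kolmogorov--Arnold iteration \cite{Arn}. The complex deformation is inspired by the exposing of boundary points of Forstneri\v c and Wold \cite{FW}.

\subsection*{Outline of the article}
\begin{itemize}
\item In \cref{sec:def}, we introduce the reference field, the Melnikov function and the complex domains.
\item In \cref{sec:geom}, we construct the complex geometry attached to a given foliation.
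\item In \cref{sec:beams}, we solve the linearized problem with polynomial bounds (\cref{th:interp}). This is the core of the proof.
\item In \cref{sec:newton}, we run the Newton scheme and prove the Main Theorem.
\end{itemize}

\subsection*{Notations}
\begin{itemize}
\item $S^1=\R/2\pi\Z$, and $D^2$ is the closed unit disk. The dot product on $\CC^3$ is bilinear. A holomorphic map is \emph{real} if it commutes with complex conjugation.
\item Points of the model plane are $x=(q,p)\in\CC^2$. We set $\varpi=dq\wedge dp$, $\zeta=p+iq$, $\eta=p-iq$ and $\psi=\zeta\eta/2$.
\item The Hamiltonian field $X_f$ is defined by $i_{X_f}\varpi=df$. The time one map of $h(\psi)$ is the twist map $T_h(\zeta,\eta)=(e^{ih'}\zeta,e^{-ih'}\eta)$.
\item For nonzero complex numbers, $z_1\simeq z_2$ means that $\arg(z_1/z_2)$ is small. Nothing is implied about the moduli. Our choices make these arguments as small as we wish, and a small absolute constant is all that is needed.
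\item $c$ and $C$ are positive constants which may change from line to line.
\end{itemize}

\section{Definitions}\label{sec:def}

\subsection{The reference field}

For $\kappa\ge0$, set
\[
a=e^\lambda+\kappa e^{-\lambda},\quad b=e^\lambda-\kappa e^{-\lambda},\quad \varrho=e^{2\lambda}+\kappa^2e^{-2\lambda},\quad \bx(\lambda,s,Z)=(a\cos s,\,b\sin s,\,Z).
\]
Where $b>0$, these are elliptic coordinates. The Euclidean metric is $\mu^2(d\lambda^2+ds^2)+dZ^2$, with $\mu^2=\varrho-2\kappa\cos2s$. For $\kappa=0$ they are cylindrical coordinates, with $R=e^\lambda$. The field $\nabla s$ is curl free and divergence free, and its lines are the ellipses on which $(\lambda,Z)$ is constant.

Let $u$ be a harmonic function with a vector potential $\bA_u$, seen as a one-form. The vacuum field $B_u=\nabla s+\nabla u$ has vector potential $-\lambda\,dZ+\bA_u$. Its flux form on a section $s=\mathrm{const}$ is $-(1+\partial_su)\,d\lambda\wedge dZ$, and its field lines solve
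\begin{equation}\label{eq:lines}
\frac{d\lambda}{ds}=\frac{\partial_\lambda u}{1+\partial_su},\qquad \frac{dZ}{ds}=\frac{\mu^2\,\partial_Zu}{1+\partial_su}.
\end{equation}

\subsection{Poincar\'e map and Melnikov function}

\begin{definition}
A \emph{normalized family} for $B_u$ is a real holomorphic map $\Phi(x,t)=(\lambda,Z)(x,t)$ which solves \eqref{eq:lines} in the complex time $t$ near paths from $-\pi$ to $\pi$, and such that $\Phi(\cdot,-\pi)$ pulls $(1+\partial_su)\,d\lambda\wedge dZ$ back to $\varpi$. We write $Y(x,t)=\bx(\lambda(x,t),t,Z(x,t))$. The \emph{Poincar\'e map} $\Pi$ and the \emph{Melnikov function} of a harmonic function $v$ are given by
\[
\Phi(x,\pi)=\Phi(\Pi(x),-\pi),\qquad \M v(x)=-\int_{-\pi}^{\pi}\bA_v(\partial_tY(x,t))\,dt .
\]
\end{definition}

\begin{lemma}\label{lem:var}
Let $\Phi_0$ be a normalized family for $B_u$, and let $\bA_\tau$ be the potential of $B_{u+\tau v}$. Move the initial points in the section $s=-\pi$ along the vector field $V_\tau$ defined there by $i_{V_\tau}d\bA_\tau=-\bA_v$. The resulting families $\Phi_\tau$ of field lines are normalized, the maps $\Pi_\tau$ are symplectic, and
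\[
\partial_\tau\Pi_\tau=D\Pi_\tau\,X_{\M_\tau v}.
\]
\end{lemma}

\begin{proof}
Let $\Xi$ be the pullback of the closed form $d\bA_\tau+d\tau\wedge\bA_v$ by $(\tau,x,t)\mapsto(\tau,Y_\tau(x,t))$. By the choice of $V_\tau$, the restriction of $\Xi$ to $t=-\pi$ is annihilated by $\partial_\tau$. Being closed, it equals $-\varpi$. The restriction to $t=\pi$ is then the pullback of $-\varpi$ by $(\tau,x)\mapsto\Pi_\tau(x)$. Since $i_{\partial_t}\Xi=-\bA_v(\partial_tY_\tau)\,d\tau$, Cartan's formula shows that the pullback of $\varpi$ by this map is $\varpi+d\tau\wedge d(\M_\tau v)$. This gives the last two claims.
\end{proof}

For $\beta\in\CC$, define
\[
e_\beta=(i\cos\beta,\,i\sin\beta,\,1),\qquad e_\beta^\perp=(-\sin\beta,\,\cos\beta,\,0).
\]
We have $e_\beta\cdot e_\beta=0$ and $e_\beta\times e_\beta^\perp=ie_\beta$. Hence any holomorphic function $v$ of $e_\beta\cdot\bx$ is harmonic, with vector potential $\bA_v=-iv\,e_\beta^\perp\cdot d\bx$. On the ellipses, for $\beta$ close to $0$,
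\begin{equation}\label{eq:null}
e_\beta\cdot\bx(\lambda,t,Z)=w_\beta-ir_\beta\big(1-\cos(t-t_\beta)\big),
\end{equation}
where
\[
r_\beta^2=\varrho+2\kappa\cos2\beta,\qquad w_\beta=Z+ir_\beta,\qquad \tan t_\beta=\frac ba\tan\beta .
\]
In particular $w_0=Z+ia$ and $\partial_\lambda r_\beta=ab/r_\beta$.

\begin{lemma}\label{lem:poly}
Let $\kappa>0$ and $u=0$. For every real polynomial $G$ there is a real harmonic polynomial $U$ with $\M U=ab\,G(\varrho,Z)$.
\end{lemma}

\begin{proof}
By Stokes' theorem, $-\M U$ is the flux of $\nabla U$ through the ellipse. For $U=\Re(e_\beta\cdot\bx)^{k+1}$ with $\beta$ real, this flux is $\pi(k+1)!\,ab\,G_k(\varrho+2\kappa\cos2\beta,Z)$, where
\[
G_k(\varrho,Z)=\sum_{0\le l\le k/2}\frac{(-1)^l\varrho^lZ^{k-2l}}{4^l\,l!\,(l+1)!\,(k-2l)!}.
\]
Since $\kappa>0$, the span of these translates contains every derivative
\[
\partial_\varrho^jG_{k+2j}=\frac{(-1)^j}{4^j}\sum_{0\le l\le k/2}\frac{(-1)^l\varrho^lZ^{k-2l}}{4^l\,l!\,(k-2l)!}\,\frac1{(l+j+1)!}.
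\]
The matrix $\big(1/(l+j+1)!\big)_{0\le l,j\le n}$ is invertible, because $(n+j+1)!/(l+j+1)!$ is a polynomial in $j$ of degree exactly $n-l$. So the span contains every monomial $\varrho^lZ^{k-2l}$.
\end{proof}

\subsection{Complex domains}

Let $I=[-\psi_-,\psi_+]$ with $\psi_\pm>0$, and let $A$ be holomorphic near $I$, with $|A(\psi)|^2>2|\psi|$ on $I$. For small $z\ge0$ and $d>0$, set $I_z=[-\psi_-+z,\psi_+-z]$ and
\begin{align*}
\K_z&=\{\psi\in I_z,\ \ |\zeta|,|\eta|\le|A(\psi)|e^{-z}\},\\
\Nb(z,d)&=\{\operatorname{dist}(\psi,I_z)<d,\ \ |\zeta|,|\eta|<|A(\Re\psi)|e^{-z}+d\}.
\end{align*}
The set $\K_z$ contains a real disk. For $\zeta\ne0$ we use the coordinates $(\psi,\vartheta)$ given by $\zeta=A(\psi)e^{i\vartheta}$, and we write $\theta=\Re\vartheta$. We call $\{\psi\in I,\ \vartheta=0\}$ the \emph{crest}. Near the crest, $\K_z=\{\psi\in I_z,\ \Im\vartheta\ge z\}$. Note that $\varpi=-d\psi\wedge d\vartheta$.

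The set $\Nb(z,d)$ is simply connected, and any two of its points are joined in it by a path of bounded length. Its points are within $Cd$ of $\K_z$, except near the origin, where they are within $C\sqrt d$. A bounded holomorphic function on $\Nb(z,d)$ has a Laurent expansion
\begin{equation}\label{eq:laurent}
f=f_0(\psi)+\sum_{m\ge1}\big(f_m(\psi)\zeta^m+f_{-m}(\psi)\eta^m\big),\qquad |f_{\pm m}(\psi)|\le\frac{\sup|f|}{(|A(\Re\psi)|e^{-z})^{m}} .
\end{equation}
If $f$ is real, then $f_{-m}(\psi)=\overline{f_m(\bar\psi)}$.

\section{The reference geometry}\label{sec:geom}

In this section, $\mathcal D=\{\psi\le\psi_*\}\subset\R^2$ is a real disk, and $\Phi_*:\mathcal D\to\R^2$ is a smooth embedding with $\Phi_*^*(d\lambda\wedge dZ)=\varpi$. We replace $\Phi_*$ by a holomorphic map whose field lines are touched by null planes.

\subsection{Exposing the crest}

\begin{proposition}\label{prop:expose}
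There exist an arbitrarily small $\kappa>0$, an interval $I$ with $\psi_+>\psi_*$, a function $A=A_0$, and a real holomorphic symplectic map $\Phi_\rf=(\lambda,Z)$ near $\K_0$, arbitrarily close to $\Phi_*$ in $\mathcal C^\infty(\mathcal D)$, with the following properties.
\begin{enumerate}
\item On $\K_0$, $\lambda$ is as close as we wish to a compact set of real numbers on which $b>0$.
\item On a neighborhood of $\K_0$, every real polynomial in $\psi$ is a uniform limit of functions $ab\,G(\varrho,Z)$, with $G$ a real polynomial.
\item On the crest, $w_0$ is equal to a constant $w_*$, and $\partial_\vartheta w_0\simeq-1$.
\item If $x\in\K_0$ and $s\in[-\pi,\pi]$ satisfy $Z+ia\cos s=w_*$, then $x$ is on the crest and $s=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a real model.} Fix $c_0>0$ with $c_0|p|<1/2$ on $\mathcal D$, and use the symplectic coordinates
\[
Q=q(1+c_0p),\qquad P=c_0^{-1}\log(1+c_0p).
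\]
Let $P_1=2+\max_{\mathcal D}P$, and call $(0,P_1)$ the tip. By attaching a thin strip, extend $\Phi_*$ to an embedding of a neighborhood of $\mathcal D\cup\{Q=0,\ 0\le P\le P_1\}$. We do so in such a way that it equals $(\lambda_1+P-P_1,-Q)$ near the tip, and that $\lambda<\lambda_1$ at all other points of this set.

Approximate the extension by a polynomial map $\Xi_1$. Let $\Xi$ be $\Xi_1$ composed with the inverse of $(Q,P)\mapsto(\int_0^Q\det D\Xi_1\,dQ',P)$. The latter map fixes the line $Q=0$, and is close to the identity on $\mathcal D$ and near the tip. Thus, for some $\psi_+>\psi_*$, $\Xi$ is an analytic symplectic embedding of a neighborhood of
\[
\Sigma=\{\psi\le\psi_+\}\cup\{Q=0,\ 0\le P\le P_1\}\subset\R^2 .
\]
It is close to $\Phi_*$ on $\mathcal D$ and to the above affine map near the tip, and the tip is the only maximum of $\lambda$ on $\Sigma$. Fix $\kappa>0$ so small that $b>0$ on $\Xi(\Sigma)$. Near the tip, $w:=w_0\circ\Xi$ satisfies $\partial_Pw\simeq i$ and $\Re\partial_Qw<0$.

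\emph{Step 2: the complex deformation.} Set
\[
J=iQ=\tfrac12(\zeta-\eta)+\tfrac{c_0}4(\zeta^2-\eta^2).
\]
For real $\psi$ and $R^2>2|\psi|$, let $R'=2\psi/R$. On the circle $\zeta=Re^{i\phi}$ of the level set of $\psi$,
\[
\Re J=\tfrac12(R-R')\cos\phi+\tfrac{c_0}4(R^2-R'^2)\cos2\phi .
\]
Both coefficients are positive. Their sum $D_\psi(R)$ increases with $R$. Exchanging $\zeta$ and $\eta$ changes the sign of $J$. By the maximum principle, on the part $|\zeta|,|\eta|\le R$ of this level set,
\begin{equation}\label{eq:J}
|\Re J|\le D_\psi(R),\quad\text{with $\Re J=D_\psi(R)$ only at $\zeta=R$, and $\Re J=-D_\psi(R)$ only at $\eta=R$.}
\end{equation}
Fix a small $\delta>0$, put $\psi_-=\delta^2/8$, and define $R(\psi)$ on $I$ by $D_\psi(R(\psi))=\delta$. The set $\K'=\{\psi\in I,\ |\zeta|,|\eta|\le R(\psi)\}$ is within $O(\delta)$ of the real disk $\{\psi\le\psi_+\}$, because $R-R'\le2\delta$. Near $\zeta=R(\psi)$ we take $(\psi,\xi)$ as coordinates, where $\xi=\delta-J$. Then $\zeta$ and $P$ are holomorphic in $(\psi,\xi)$ and real for real arguments. At $\xi=0$ we have $\partial_\xi\zeta<0$ and $0<P\le P_1-1$.

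For small $\gamma>0$, define
\[
\Phi_\rf=\Xi\big(Q,\,P+g(Q)\big),\qquad g(Q)=-\gamma\log(\delta^2+Q^2),\qquad |\Im Q|<\delta .
\]
This map is real and symplectic, and tends to $\Xi$ in $\mathcal C^\infty(\mathcal D)$ as $\gamma\to0$. Below, $o(1)$ refers to this limit, with $\delta$ fixed.

Let $w_*=w(-i\delta,P_1)$. Near $(-i\delta,P_1)$, the curve $w=w_*$ is a graph $P=P_1+f(\xi)$ with $f(0)=0$. Consider
\[
\Theta=P+g-P_1-f(\xi)=-\gamma\log\xi+P(\psi,0)-P_1-\gamma\log2\delta+O(\xi),
\]
where the remainder is holomorphic near $\xi=0$. By Rouch\'e's theorem, $\Theta$ has a simple zero
\[
\xi_*(\psi)=(1+o(1))\,\xi_0(\psi),\qquad \xi_0(\psi)=\frac1{2\delta}\exp\frac{P(\psi,0)-P_1}{\gamma},
\]
which is holomorphic in $\psi$. We set $A_0(\psi)=\zeta(\psi,\xi_*(\psi))$. Then $w_0=w_*$ on the crest. Moreover $\partial_\vartheta\xi\simeq-i$ there, so that
\[
\partial_\vartheta w_0=\partial_Pw\,\partial_\xi\Theta\,\partial_\vartheta\xi\simeq i\cdot(-1)\cdot(-i)=-1 .
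\]
This proves (3).

\emph{Step 3: position of the image.} We have $\delta-D_\psi(|A_0(\psi)|)=(1+o(1))\xi_0(\psi)>0$. By \eqref{eq:J}, $|\Im Q|<\delta$ on $\K_0$, and there
\[
|\Im g|\le\pi\gamma,\qquad -o(1)\le\Re g\le P_1-P(\psi,0)+o(1).
\]
Also $g\to0$ unless $Q\to\pm i\delta$. In that case, by \eqref{eq:J}, $x$ approaches the crest or its conjugate, and $P\to P(\psi,0)$. Therefore all limit points of $(Q,P+g)$ on $\K_0$ belong to
\[
\Sigma_\delta=(Q,P)(\K')\cup\{Q=\pm i\delta,\ 0\le P\le P_1\},
\]
which is within $O(\delta)$ of $\Sigma$. So $\Phi_\rf$ is defined near $\K_0$, and (1) holds.

Since $\partial_\lambda\varrho=2ab>0$, the functions $(\varrho,Z)$ are coordinates near $\Xi(\Sigma)$. A compact subset of $\R^2$ has a basis of polynomially convex compact neighborhoods in $\CC^2$. By the Oka--Weil theorem \cite[Theorem 2.7.7]{Hor}, $\Xi^{-1}$ and $1/ab$ are uniform limits of polynomials in $(\varrho,Z)$ on a complex neighborhood of $\Xi(\Sigma)$, which does not depend on $\delta$. Hence, on a small compact neighborhood of $\K_0$, the closed algebra generated by $\varrho$ and $Z$ contains $1/ab$, $Q$ and $P+g(Q)$. By Runge's theorem in the strip, it contains $g(Q)$. It thus contains $P$, $e^{\pm c_0P}$, $p$, $q$ and $\psi$. Symmetrizing the approximating polynomials under conjugation gives (2).

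\emph{Step 4: proof of (4).} The equation in (4) reads
\begin{equation}\label{eq:touch}
w-w_*=ia(1-\cos s).
\end{equation}
For small $\delta$, its only solution in $\Sigma_\delta\times[-\pi,\pi]$ is $(-i\delta,P_1,0)$. Indeed, taking imaginary parts forces a solution to be near the tip, hence on one of the two segments. Near the tip, $\Im w$ increases with $P$, and it is smaller on $Q=i\delta$ than on $Q=-i\delta$, whereas the right-hand side of \eqref{eq:touch} has nonnegative imaginary part.

Consequently, any solution in $\K_0\times[-\pi,\pi]$ satisfies $(Q,P+g)=(-i\delta,P_1)+o(1)$, and lies in the chart $(\psi,\xi)$ with $\Re\xi>0$. As $g\ge1-o(1)$ in real part, $\xi$ is exponentially small in $1/\gamma$. Since $|\xi-\xi_*|\le\max(|\xi|,|\xi_*|)\,|\log(\xi/\xi_*)|$, we obtain
\[
w-w_*=(\partial_Pw+o(1))\,\Theta,\qquad \Theta=-(1+o(1))\,\gamma\log(\xi/\xi_*).
\]
If $s=0$, this gives $\xi=\xi_*$. If $s\ne0$, \eqref{eq:touch} gives $l:=-\log(\xi/\xi_*)\simeq1$. Then $1-e^{-l}\simeq1$, so $\xi-\xi_*\simeq-1$. Since $\partial_\xi\log\zeta\simeq-1$, it follows that $|\zeta|>|A_0(\psi)|$, which is impossible on $\K_0$.
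\end{proof}

\subsection{Contours of integration}

From now on, $\kappa$ and $\Phi_\rf$ are fixed. Let $\Phi(x,t)$ be holomorphic and $\mathcal C^1$ close to $\Phi_\rf(x)$, and let $Y$ be as before. For $x$ near the crest and $t$ near $0$, the equation $e_\beta\cdot\partial_tY=0$ has a unique small solution $\beta(x,t)$. For $\Phi=\Phi_\rf$ it is given by $t_\beta=t$. We define
\[
\Lambda(x,t)=\frac{e_\beta\cdot\partial_\psi Y}{e_\beta\cdot\partial_\vartheta Y},\qquad \beta=\beta(x,t).
\]
We shall follow the field line of $x$ along a contour $t=s+iy(x,s)$, $s\in[-\pi,\pi]$, and we write $\hat Y(x,s)=Y(x,s+iy(x,s))$. To a point $(x_0,s_0)$ we attach the affine function
\begin{equation}\label{eq:W}
W(\bx)=i\,\frac{e_\beta\cdot(\bx-Y(x_0,t_0))}{e_\beta\cdot\partial_\vartheta Y(x_0,t_0)},\qquad t_0=s_0+iy(x_0,s_0),\quad\beta=\beta(x_0,t_0).
\end{equation}
At $(x_0,s_0)$ we have $d(W\circ\hat Y)=i\,d\vartheta+i\Lambda\,d\psi$. Thus, when $\Lambda$ is real, $\Re W$ is stationary in the variables $(\psi,\theta,s)$.

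\begin{proposition}\label{prop:contour}
Let $\Phi=\Phi_\rf$. There exist a function $A$ arbitrarily close to $A_0$, a smooth curve $\mathcal C=\{(\psi,\vartheta,s)=(\psi,0,s(\psi)),\ \psi\in I\}$, and a smooth real valued function $y=y_\rf$ near $\K_0\times[-\pi,\pi]$ with the following properties.
\begin{enumerate}
\item $y_\rf(\bar x,s)=-y_\rf(x,s)$, and $y_\rf$ vanishes for $x$ near the real plane and for $s$ near $\pm\pi$.
\item $\Lambda(x,s+iy_\rf)$ is real near $\mathcal C$. On $\mathcal C$ it vanishes, and $\Re\partial_t\Lambda>0$.
\item For $(x_0,s_0)\in\mathcal C$, the function $W\circ\hat Y$ vanishes on $\K_0\times[-\pi,\pi]$ only at $(x_0,s_0)$. The restriction of its real part to $\vartheta=0$ has a negative definite Hessian in $(\psi,s)$ at this point.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a small $r_0>0$, then $\sigma>0$, then $\sigma'>0$, with $\sigma'\ll\sigma\ll r_0$. Let $\beta(\psi)=i(\sigma-\sigma'\psi)$. We define the new crest $x(\psi)$, and thereby $A$, by the differential equation
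\[
dw_{\beta}\big(x'(\psi)\big)\big|_{\beta=\beta(\psi)}=0,\qquad A(0)=A_0(0).
\]
For $\sigma=\sigma'=0$ the solution is $A_0$, so $A$ is holomorphic near $I$ and close to $A_0$. In the new coordinates, $\partial_\psi w_{\beta}=0$ on the crest for $\beta=\beta(\psi)$, and $\partial_\vartheta w_\beta\simeq-1$. As $\lambda_\psi Z_\vartheta-\lambda_\vartheta Z_\psi=-1$, it follows that $\lambda_\psi=-1/\partial_\vartheta w_\beta\simeq1$ on the crest.

Let $t(\psi)\simeq i$ be the value of $t_{\beta(\psi)}$ at $x(\psi)$, and let $s(\psi)=\Re t(\psi)$. A direct computation gives
\[
\Lambda=\frac{Z_\psi+i\mu\lambda_\psi}{Z_\vartheta+i\mu\lambda_\vartheta},\qquad
\partial_t\Lambda=\frac{-2i\kappa\sin2t}{\mu\,(Z_\vartheta+i\mu\lambda_\vartheta)^2}.
\]
At $(x(\psi),t(\psi))$ we therefore have $\Lambda=0$ and $\partial_t\Lambda\simeq1$. Near $\mathcal C$, the equation $\Im\Lambda(x,s+iy)=0$ has a smooth solution $y_*$, which equals $\Im t(\psi)$ on $\mathcal C$ and has a small slope in $s$.

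On $\mathcal U=\{|\vartheta|<r_0,\ |s|<r_0\}$, set $y_\rf=\Im t(\psi)+\varphi_0\,(y_*-\Im t(\psi))$, where the cutoff $\varphi_0$ equals $1$ near $\mathcal C$ and has a very thin support. Outside $\mathcal U$, cut $\Im t(\psi)$ off to zero before $|\vartheta|$ or $|s|$ reaches $2r_0$. Finally, extend $y_\rf$ to the conjugate region by (1). Then (1) and (2) hold. For real $\psi$, with $\tilde s=s-s(\psi)$, we have on $\mathcal U$
\begin{equation}\label{eq:slope}
|y_\rf-\Im t(\psi)|\le c_1|\tilde s|+c_2|\vartheta|^{1/2}.
\end{equation}
Here $c_1$ is of the size of the arguments hidden in $\simeq$, and $c_2$ can be made arbitrarily small by thinning the support of $\varphi_0$.

We prove (3) at $x_0=x(\psi_0)$, with $\beta_0=\beta(\psi_0)$. Outside $\mathcal U$, $W\circ\hat Y$ does not vanish for small $\sigma$, by compactness and \cref{prop:expose}(4). To treat $\mathcal U$, consider
\[
D:=w_{\beta_0}(x(\psi))-w_{\beta_0}(x_0)=\int_{\psi_0}^{\psi}i\lambda_\psi\,ab\,\Big(\frac1{r_{\beta_0}}-\frac1{r_{\beta(\psi')}}\Big)\,d\psi' .
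\]
Since $\cos2\beta(\psi')=\cosh2(\sigma-\sigma'\psi')$ is decreasing, $D\simeq-i$ for $\psi\ne\psi_0$, and $|D|$ is comparable to $\sigma\sigma'(\psi-\psi_0)^2$. Moreover, on the contour,
\[
t-t_{\beta_0}=\tilde s+i(y_\rf-\Im t(\psi))+O\big(|\vartheta|+\sigma'|\psi-\psi_0|\big).
\]
Insert these facts in \eqref{eq:null}, and use \eqref{eq:slope}, $\sigma'\ll\sigma$ and the smallness of $r_0$. Evaluating the coefficients at $x(\psi)$, we get
\[
e_{\beta_0}\cdot\hat Y-w_{\beta_0}(x_0)=-|\partial_\vartheta w_{\beta_0}|\,\vartheta-i|D|-\tfrac i2|r_{\beta_0}|\,\tilde s^2+\mathcal E,
\]
where $|\mathcal E|$ is at most one tenth of the sum of the moduli of the three main terms. On $\K_0$ we have $\Im\vartheta\ge0$, so the sum of these terms has modulus at least $1/\sqrt2$ times the sum of their moduli. Hence $|W|\ge c\,(|\vartheta|+(\psi-\psi_0)^2+\tilde s^2)$ on $\mathcal U$. For $\vartheta=0$, the same formula gives $\Re W\le-c\,((\psi-\psi_0)^2+\tilde s^2)$.
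\end{proof}

\section{Prescribing the resonances}\label{sec:beams}

We fix $A$ and $y_\rf$ as in \cref{prop:contour}. During the Newton scheme the field lines will move, and the contours have to follow them. Fix a cutoff $0\le\varphi\le1$, equal to $1$ near $\mathcal C$, and supported where $\Lambda$ is real and $\Re\partial_t\Lambda>0$ along the reference contour.

\begin{definition}\label{def:adm}
A pair $(\Phi,y)$ is \emph{admissible at scale $(z,d)$}, with tolerance $\delta_0$, if the following conditions hold.
\begin{itemize}
\item $y$ is smooth on $\Nb(z,d)\times[-\pi,\pi]$ and odd under conjugation of $x$. It satisfies $|y-y_\rf|<\delta_0$, and $y=y_\rf$ outside the support of $\varphi$ and its conjugate.
\item $\Phi$ is real and holomorphic on the tube
\[
\Tb=\{(x,t):\ x\in\Nb(z,d),\ |t-s-iy(x,s)|<d\text{ for some }s\in[-\pi,\pi]\},
\]
and $\|\Phi-\Phi_\rf\|_{\mathcal C^{20}(\Tb)}<\delta_0$.
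\item On the support of $\varphi$,
\begin{equation}\label{eq:contour}
\varphi\,\Im\Lambda(x,s+iy)+(1-\varphi)(y-y_\rf)=0 .
\end{equation}
\end{itemize}
\end{definition}

For small $\delta_0$, the derivative in $y$ of the left-hand side of \eqref{eq:contour} is bounded below by a positive constant. Implicit differentiation then gives $\|y-y_\rf\|_{\mathcal C^{19}}\le C\delta_0$.

Given a strictly monotone function $\iota$ on $I_z$, a \emph{resonance} is a pair of integers $\rho=(m,n)$, with $1\le m\le1/d$, such that $\iota(\psi_\rho)=n/m$ for some $\psi_\rho\in I_z$. We set
\[
M_\rho f=\frac1{2\pi}\int_{S^1}f(\psi_\rho,\theta+iz)\,e^{-im\theta}\,d\theta=f_m(\psi_\rho)\,(A(\psi_\rho)e^{-z})^m .
\]

\begin{theorem}\label{th:interp}
There are positive constants $\delta_0,z_0,d_0,\iota_0,\nu_0,C$ with the following property. Let $(\Phi,y)$ be admissible at scale $(z,d)$, with $z\le z_0$ and $d\le d_0$. Suppose that, on $I_z$,
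\[
0<|\iota|\le\iota_0,\qquad 0<|\iota'|\le\nu_0|\iota| .
\]
Then, for any complex numbers $\xi_\rho$ indexed by the resonances, there is a real harmonic function $v$ such that $M_\rho\M v=\xi_\rho$ for every $\rho$. Both $v$ and $\bA_v$ are single valued and holomorphic on $Y(\Tb)$, and bounded there by $d^{-C}\max|\xi_\rho|$.
\end{theorem}

All constants in this section are uniform in $\Phi$, $y$, $z$, $d$ and $\iota$. We take $z_0$ so small that $[0,\psi_*]$ lies in the interior of $I_{z_0}$, and $|A|^2e^{-2z_0}>2|\psi|$ on $I$.

\subsection{Harmonic beams}

Let $\alpha=(\psi_0,\theta_0,\Lambda_0)$, with $\psi_0\in I_z$ and $\theta_0,\Lambda_0\in[-r_1,r_1]$. Let $x_0$ be the point $(\psi,\vartheta)=(\psi_0,\theta_0+iz)$. Near $\mathcal C$, the function $s\mapsto\Lambda(x_0,s+iy(x_0,s))$ is real, with nonzero derivative. If $r_1$, $z_0$ and $\delta_0$ are small, it takes the value $\Lambda_0$ at a unique $s_0$ near $s(\psi_0)$. With $W$ given by \eqref{eq:W}, define
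\[
S_\alpha=\frac W{1-\Gamma W},\qquad v_{\alpha,k}=e^{kS_\alpha},\qquad k>0 .
\]
The \emph{beam} $v_{\alpha,k}$ is a function of $e_\beta\cdot\bx$, and is therefore harmonic.

\begin{lemma}\label{lem:peak}
If $\Gamma$ is large, and then $r_1,z_0,\delta_0$ are small, we have on $\K_z\times[-\pi,\pi]$
\[
|1-\Gamma W\circ\hat Y|\ge c,\qquad \Re S_\alpha\circ\hat Y\le-c\operatorname{dist}\big(\,\cdot\,,(x_0,s_0)\big)^2 .
\]
At $(x_0,s_0)$, $S_\alpha\circ\hat Y$ vanishes and has differential $i\,d\vartheta+i\Lambda_0\,d\psi$. For $k\le1/d$ and $d$ small, $v_{\alpha,k}$ and its vector potential are bounded by $C$ on $Y(\Tb)$.
\end{lemma}

\begin{proof}
We have $\Re S_\alpha=f/|1-\Gamma W|^2$, with $f=\Re W-\Gamma|W|^2$. For every admissible pair and every $\alpha$, the function $f\circ\hat Y$ vanishes at $(x_0,s_0)$, is stationary there in $(\psi,\theta,s)$, and has derivative $-1$ in $\Im\vartheta$.

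Consider first the reference pair, with $z=\theta_0=\Lambda_0=0$. The Hessian in $(\psi,\theta,s)$ is that of $\Re W$ minus $2\Gamma\,d\theta^2$. By \cref{prop:contour}(3), it is negative definite for large $\Gamma$. Thus $f\le-c\operatorname{dist}^2$ in a neighborhood of $(x_0,s_0)$ in $\K_0\times[-\pi,\pi]$, and this remains true when $\Gamma$ increases. Outside this neighborhood, $|W|\ge c$, so that $f\le-c$ for larger $\Gamma$. These choices are uniform in $\psi_0\in I$.

Now fix $\Gamma$. The negativity of the Hessian, and that of $f$ away from $(x_0,s_0)$, are open conditions, while the first order conditions hold exactly. So $f\le-c\operatorname{dist}^2$ in general. Since $f=0$ where $W=1/\Gamma$, the two inequalities follow.

Finally, the points of $\Tb$ are within $Cd$ of the contours over $\K_z$, except when $x$ is near the origin, where $\Re S_\alpha\le-c$. Hence $\Re S_\alpha\le Cd$ on $Y(\Tb)$.
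\end{proof}

We now compute the effect of a beam on a resonance $\rho=(m,n)$. Set
\[
P_\rho=\Big(\frac{m-k}{\sqrt k},\ \sqrt k\,(\psi_\rho-\psi_0)\Big),\qquad \langle P\rangle=1+|P|,\qquad v^*(\bx)=\overline{v(\bar\bx)} .
\]

\begin{lemma}\label{lem:amp}
For $k$ large,
\begin{gather*}
M_\rho\M v_{\alpha,k}=k^{-1}e^{-im\theta_0+ik\Lambda_0(\psi_\rho-\psi_0)}\,\mathcal A_{\alpha,k}(P_\rho)+O(m^{-2}k^{-3}),\\
M_\rho\M v_{\alpha,k}^*=O(m^{-2}k^{-3}).
\end{gather*}
The amplitude $\mathcal A_{\alpha,k}(P)$ and its derivatives of order at most $3$ in $(\theta_0,\Lambda_0)$ are bounded by $C\langle P\rangle^{-10}$. Moreover, $|\mathcal A_{\alpha,k}(P)|\ge c$ for $|P|\le2$.
\end{lemma}

\begin{proof}
By definition,
\[
M_\rho\M v_{\alpha,k}=\frac i{2\pi}\iint e^{kS_\alpha\circ\hat Y}\,\big(e_\beta^\perp\cdot\partial_s\hat Y\big)\,e^{-im\theta}\,d\theta\,ds,
\]
where the integrand is evaluated at $(\psi_\rho,\theta+iz,s)$. Insert a fixed cutoff in $(\theta-\theta_0,s-s_0)$, equal to $1$ near $0$. In the complementary part, $\Re S_\alpha\le-c$, and two integrations by parts in $\theta$ give $O(m^{-2}k^2e^{-ck})$. The same argument applies to $v_{\alpha,k}^*$, since the conjugate of the circle $|\zeta|=|A|e^{-z}$ stays away from $x_0$.

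In the main part, write $S_\alpha\circ\hat Y=i(\theta-\theta_0)+i\Lambda_0(\psi-\psi_0)+S_2$. The function $S_2$ vanishes to second order at $(\psi_0,\theta_0,s_0)$, and $\Re S_2\le-c\operatorname{dist}^2$. The substitution $(\theta,s)=(\theta_0,s_0)+(\theta',s')/\sqrt k$ gives the stated formula, with
\[
\mathcal A_{\alpha,k}(P_1,P_2)=\iint e^{-iP_1\theta'}\,\big(e^{kS_2}H\big)\Big(\psi_0+\frac{P_2}{\sqrt k},\theta_0+\frac{\theta'}{\sqrt k},s_0+\frac{s'}{\sqrt k}\Big)\,d\theta'ds' .
\]
Here $H$ is the cutoff times $\frac i{2\pi}e_\beta^\perp\cdot\partial_s\hat Y$. It does not vanish at the center, because $e^\perp_\beta$ is nearly parallel to $\partial_s\hat Y$ there.

Since $S_2$ vanishes to second order for every $\alpha$, the derivatives of the rescaled $kS_2$ in $(\theta',\theta_0,\Lambda_0)$, up to order $13$, are $O(1+P_2^2+\theta'^2+s'^2)$. Ten integrations by parts in $\theta'$, together with the Gaussian decay, give the upper bounds. As $k\to\infty$, the amplitude converges, uniformly for $|P|\le2$, to a nonzero multiple of a Gaussian integral. Its quadratic form ranges in a compact set of forms with negative definite real part. Such an integral never vanishes, which gives the lower bound.
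\end{proof}

\subsection{Proof of the interpolation theorem}

\begin{proof}[Proof of \cref{th:interp}]
We argue by duality. Let $(\gamma_\rho)$ be complex numbers with $\sum|\gamma_\rho|^2=1$. We look for a beam which this combination of resonances detects. Let $L$ be a large constant, to be chosen first, and let $k_0=1/(2\iota_0)$. Every resonance has $m\ge2k_0$. We consider $k\in[k_0,1/d]$.

\emph{Step 1: the resonances are separated.} Suppose that $\iota_0\le1/(2L)$ and that $\nu_0$ is small. We claim that the points $(m,k\psi_\rho)$ with $m\le2k$ are at mutual distance at least $L$. Take $\rho\neq\rho'$ with $|m-m'|<L$. Then
\[
\iota(\psi_\rho)-\iota(\psi_{\rho'})=\frac{n-n'-(m-m')\,\iota(\psi_{\rho'})}m .
\]
The numerator has modulus at least $1/2$ if $n\ne n'$, and at least $|\iota(\psi_{\rho'})|$ if $n=n'$. On the other hand, the left-hand side has modulus at most $2\nu_0|\iota(\psi_{\rho'})|\,|\psi_\rho-\psi_{\rho'}|$. Hence $k|\psi_\rho-\psi_{\rho'}|\ge1/(4\nu_0)\ge L$.

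\emph{Step 2: almost orthogonality.} Set
\[
\mathcal S(\alpha,k)=\sum_{m\le2k}\gamma_\rho\,e^{-im\theta_0+ik\Lambda_0(\psi_\rho-\psi_0)}\mathcal A_{\alpha,k}(P_\rho).
\]
Let $\varphi_1(\theta_0,\Lambda_0)\ge0$ be a fixed smooth function of integral $1$, supported in $(-r_1,r_1)^2$. Expand $\iint\varphi_1|\mathcal S|^2d\theta_0d\Lambda_0$. After three integrations by parts, the term of index $\rho\ne\rho'$ is at most
\[
C\,|\gamma_\rho\gamma_{\rho'}|\,\langle P_\rho\rangle^{-10}\langle P_{\rho'}\rangle^{-10}\,\big|(m,k\psi_\rho)-(m',k\psi_{\rho'})\big|^{-3}.
\]
By Step 1, the sum over $\rho'$ of the last factor is at most $CL^{-3}$. Therefore
\[
\iint\varphi_1|\mathcal S|^2\,d\theta_0d\Lambda_0\ \ge\ \sum_{m\le2k}|\gamma_\rho|^2\Big(c\,\mathbf 1_{|P_\rho|\le2}-CL^{-3}\langle P_\rho\rangle^{-20}\Big).
\]
Now integrate over $\psi_0\in I_z$ and $k\in[k_0,1/d]$. For each $\rho$, the set $\{|P_\rho|\le2\}$ has measure at least $c$, as it contains the points with $m-\sqrt m\le k\le m$ and $|\psi_0-\psi_\rho|\le k^{-1/2}$. The integral of $\langle P_\rho\rangle^{-20}$ over $k\ge m/2$ is at most $C$. Fixing $L$ large, we obtain
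\begin{equation}\label{eq:lower}
\int\varphi_1\,|\mathcal S|^2\,d\alpha\,dk\ge c ,
\end{equation}
with $c$ independent of $\iota_0$.

\emph{Step 3: conclusion.} For $m>2k$ we have $\langle P_\rho\rangle^{-10}\le Cm^{-2}k^{-3}$. Moreover $\sum_\rho m^{-4}\le C$, since there are at most $2m+1$ resonances with a given $m$. For $\phi\in\R$, let $v^\phi=e^{i\phi}v_{\alpha,k}+e^{-i\phi}v_{\alpha,k}^*$. This is a real harmonic function, and \cref{lem:amp} gives
\[
k\,\max_\phi\ \Re\sum_\rho\gamma_\rho M_\rho\M v^\phi\ \ge\ |\mathcal S(\alpha,k)|-Ck^{-2}.
\]
The square of the last term has integral $O(k_0^{-3})$, which is negligible in \eqref{eq:lower} if $\iota_0$ is small. So there exist $\alpha$, $\phi$ and $k\le1/d$ such that
\[
\Re\sum_\rho\gamma_\rho M_\rho\M v^\phi\ge c\,d^{3/2}.
\]
As $(\gamma_\rho)$ was an arbitrary unit vector, the convex hull of the compact set of vectors $(M_\rho\M v^\phi)_\rho$ contains the Euclidean ball of radius $cd^{3/2}$. There are at most $Cd^{-2}$ resonances. Thus $(\xi_\rho)$ is produced by a finite real combination of functions $v^\phi$, the sum of whose coefficients is at most $Cd^{-5/2}\max|\xi_\rho|$ in absolute value. The bound on $Y(\Tb)$ follows from \cref{lem:peak}, since $Y(\Tb)$ is invariant under conjugation.
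\end{proof}

\section{Removing the islands}\label{sec:newton}

We fix the constants of \cref{th:interp}. Then we fix $\nu>0$ with $\nu\le\min(1,\nu_0/3)$ and $\nu\max_I|\psi|\le1/10$, and set $h_\nu=\psi+\nu\psi^2/2$.

\subsection{An approximate solution}

\begin{lemma}\label{lem:start}
There exist a real harmonic polynomial $U$ and a real holomorphic function $h^0(\psi)$ with the following property. For each $N$ and all small real $\varepsilon$, the field $B_{\varepsilon U}$ has a normalized family $\Phi$ such that
\[
\Pi=T_h+O(\varepsilon^{N+1}),\qquad h=\varepsilon h^0+O(\varepsilon^2),
\]
where $h$ is a real holomorphic function of $\psi$. These objects are defined on complex neighborhoods of $\K_0$ and of the reference contours which do not depend on $\varepsilon$ or $N$. On them, $\Phi$ and $h^0$ may be taken as close as we wish to $\Phi_\rf$ and $h_\nu$.
\end{lemma}

\begin{proof}
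The map $\Phi_\rf$ is a normalized family for $B_0$, with $\Pi=\mathrm{id}$. By \cref{lem:poly} and \cref{prop:expose}(2), we can choose $U$ so that $f=\M U$ is arbitrarily close to $h_\nu$ on a fixed set $\Nb(0,d_*)$.

If $h'$ is close to $h_\nu'$, the equation $X_h\chi=g-g_0$ is solved by $\chi_m=g_m/(imh')$, in the notation of \eqref{eq:laurent}. There are no small divisors. The usual quadratic iteration on shrinking domains thus gives a real symplectic map, close to the identity on $\Nb(0,d_*/2)$, which transforms $f$ into a function $h^0(\psi)$ close to $h_\nu$. We compose $\Phi_\rf$ with this map.

\cref{lem:var} now gives normalized families for $B_{\varepsilon U}$, holomorphic in $\varepsilon$, with $\Pi=T_{\varepsilon h^0}+O(\varepsilon^2)$. Suppose that $T_h^{-1}\circ\Pi=\mathrm{id}+\varepsilon^{n+1}V+O(\varepsilon^{n+2})$ for some $n\ge1$. As this map is symplectic and the domain is simply connected, $V=X_g$ for a real function $g$. Let $X_{h^0}\chi=g-g_0$. Conjugate $\Pi$ by the time one map of $\varepsilon^n\chi$, and replace $h$ by $h+\varepsilon^{n+1}g_0$. The error becomes $O(\varepsilon^{n+2})$. We repeat this finitely many times, staying on $\Nb(0,d_*/4)$.
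\end{proof}

\subsection{The Newton step}

Fix a small $\varepsilon\ne0$. We call $(u,\Phi,y,h)$ an \emph{approximate solution at scale $(z,d)$ with error $E$} if the following conditions hold.
\begin{itemize}
\item $(\Phi,y)$ is admissible at scale $(z,d)$, and $\Phi$ is a normalized family for $B_u$. The real harmonic function $u$ and its potential are holomorphic on $Y(\Tb)$, and $|\nabla u|<\delta_0$ there.
\item $h$ is real and holomorphic on the $d$-neighborhood of $I_z$, and $\|h/\varepsilon-h_\nu\|_{\mathcal C^2}<\nu/10$ there.
\item $\Pi=T_h\circ F$ on $\Nb(z,d/2)$, with $|F-\mathrm{id}|\le E$.
\end{itemize}
For small $\varepsilon$, the function $\iota=h'/2\pi$ then satisfies the assumptions of \cref{th:interp}. Also, $T_h^{\pm1}$ maps $\Nb(z,d')$ into $\Nb(z,3d'/2)$ for $d'\le d/2$.

\begin{proposition}\label{prop:step}
There is $C_1$ with the following property, for small $\varepsilon$. Consider an approximate solution at scale $(z,d)$ with error $E$, where $d\le|\varepsilon|$, $z+\sqrt d\le z_0$ and $E\le d^{2C_1}$. Assume that the strict inequalities in its definition hold with a margin $d^{-C_1}E$. Then there is an approximate solution at scale $(z+\sqrt d,d^{5/4})$ with error
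\[
d^{-C_1}\big(E^2+Ee^{-1/(2\sqrt d)}\big).
\]
On the new domains, it differs from the old one by at most $d^{-C_1}E$ in $\mathcal C^{20}$.
\end{proposition}

\begin{proof}
We use Cauchy estimates freely. They cost fixed powers of $d$, and so does a factor $1/|\varepsilon|$. We write $O_1$ and $O_2$ for quantities bounded by $d^{-C}E$ and $d^{-C}E^2$.

Let $\ell=(q\,dp-p\,dq)/2$. The form $F^*\ell-\ell$ is closed, hence exact. It equals $i_{F-\mathrm{id}}\varpi+d(\ell(F-\mathrm{id}))+O_2$. Therefore $F=\mathrm{id}+X_f+O_2$ on $\Nb(z,d/3)$, for a real function $f=O_1$.

By \cref{th:interp}, there is a real harmonic function $v=O_1$ such that $g=f+\M v$ satisfies $M_\rho g=0$ for all resonances. In the coordinates given by $\Phi$, the change in \eqref{eq:lines} caused by $v$ is $O_1$, which is much smaller than $d$. The families $\Phi_\tau$ of \cref{lem:var} thus exist for $0\le\tau\le1$ on a slightly smaller tube, and $\M_\tau v=\M v+O_2$. Hence the Poincar\'e map of $B_{u+v}$ is
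\[
\Pi_1=T_h\circ(\mathrm{id}+X_g+O_2)\quad\text{on }\Nb(z,d/4).
\]

Let $z'=z+\sqrt d$. For $1\le m\le1/d$, define
\[
\chi_m=\frac{g_m}{e^{imh'}-1},\qquad \chi_{-m}(\psi)=\overline{\chi_m(\bar\psi)} .
\]
Since $h$ is real and $h''$ is close to $\varepsilon\nu$, the zeros of the denominator within $d/4$ of $I_{z'}$ are real and simple. They are points $\psi_\rho$ of $I_z$, so $g_m$ vanishes at each of them. They are more than $d$ apart, and at distance at least $d/32$ from them the denominator has modulus at least $c|\varepsilon|d$. The weight $|A(\Re\psi)|^m$ varies by a bounded factor over distances of order $d$. By \eqref{eq:laurent} and the maximum principle near the zeros, the real function
\[
\chi=\sum_{1\le m\le1/d}\big(\chi_m\zeta^m+\chi_{-m}\eta^m\big)
\]
is holomorphic and $O_1$ on $\Nb(z',d/8)$. It satisfies $\chi\circ T_h-\chi=g-g_0-g_>$, where $g_>$ collects the modes $|m|>1/d$ of $g$. On $\Nb(z',d/8)$, \eqref{eq:laurent} gives $|g_>|\le d^{-C}Ee^{-1/(2\sqrt d)}$.

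Let $\Psi$ be the time one map of $\chi$. On $\Nb(z',d/32)$,
\[
\Psi^{-1}\circ\Pi_1\circ\Psi=T_h\circ(\mathrm{id}+X_{g+\chi-\chi\circ T_h}+O_2)=T_{h+g_0}\circ(\mathrm{id}+X_{g_>}+O_2).
\]
The new solution consists of $u+v$, $\Phi_1(\Psi(x),t)$ and $h+g_0$, together with a new contour. The left-hand side of \eqref{eq:contour} has changed by $O_1$, and its derivative in $y$ is bounded below. So it has a zero within $O_1$ of the old one, which defines the new contour. The new tube has width $d^{5/4}\ll d$, and is therefore contained in the region where all these estimates hold.
\end{proof}

\subsection{Proof of the Main Theorem}

\emph{Step 1: choice of coordinates.} There is a diffeomorphism $\mathsf f$ from a disk $\mathcal D=\{\psi\le\psi_*\}$ onto $D^2$, mapping centered circles to centered circles, such that $\Phi_*=(\log R,Z)\circ\mathsf f$ is symplectic. Indeed, first choose the orientation and reparametrize the radius so that the areas enclosed by the circles agree. The two area forms then differ by $d(f\,d\psi)$ for a smooth function $f$, and Moser's vector field is tangent to the circles.

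Fix $\ell\ge1$ such that $\mathcal V$ contains a $\mathcal C^\ell$ ball around $\mathcal F$. Apply \cref{sec:geom,sec:beams} to $\Phi_*$. By taking $\kappa$ small and $\Phi_\rf$ close to $\Phi_*$, we make the embedding
\[
\mathcal G_\rf(s,x)=\bx\big(\lambda_\rf(x),s,Z_\rf(x)\big)
\]
as close as we wish to $\mathcal F(s,\mathsf f(x))$ in $\mathcal C^\ell(S^1\times\mathcal D)$.

\emph{Step 2: the iteration.} Fix $N$ much larger than $C_1+\ell$. For small $\varepsilon$, \cref{lem:start} and the implicit function theorem applied to \eqref{eq:contour} give an approximate solution at scale $(0,|\varepsilon|)$ with error $|\varepsilon|^N$. We may assume that its strict inequalities hold with half their tolerances. Set
\[
d_j=|\varepsilon|^{(5/4)^j},\qquad E_j=|\varepsilon|^{N(3/2)^j},\qquad z^{(j)}=\sum_{l<j}\sqrt{d_l}.
\]
For small $\varepsilon$, we have $z^{(j)}\le z_0$ and
\[
d_j^{-C_1}\big(E_j^2+E_je^{-1/(2\sqrt{d_j})}\big)\le E_{j+1}
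\]
for all $j$. Moreover $\sum_jd_j^{-C_1-\ell-2}E_j=O(\varepsilon^2)$. Hence \cref{prop:step} applies indefinitely. It produces approximate solutions $(u_j,\Phi_j,y_j,h_j)$ at scale $(z^{(j)},d_j)$ with error $E_j$.

\emph{Step 3: the limit.} The contours are real over the real disk $\mathcal D'=\{\psi\le\psi_+-z_0\}$. Since $\sum_jd_j^{-C}E_j<\infty$ for every $C$, Cauchy estimates show that $\Phi_j$ converges in $\mathcal C^\infty(\mathcal D'\times[-\pi,\pi])$ to a map $\Phi$, and that $h_j$ converges in $\mathcal C^\infty(I_{z_0})$ to a function $h$. The map $\Phi$ is $\mathcal C^\ell$ close to $\Phi_\rf$, and $h=\varepsilon h^0+O(\varepsilon^2)$ in $\mathcal C^2$.

For each $j$, the set $Y(\mathcal D'\times[-\pi,\pi])$ lies in $Y_j(\Tb_j)$, at distance at least $cd_j$ from its boundary. So $u_j$ converges on this set, with all derivatives, to a function $u$ which is harmonic in its interior. The curves $Y(x,\cdot)$ are field lines of $B_u$, and
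\[
\Phi(x,\pi)=\Phi(T_h(x),-\pi).
\]
Define
\[
\mathcal G(s,x)=Y\big(T_{-(s+\pi)h/2\pi}(x),\,s\big),\qquad s\in[-\pi,\pi].
\]
This map takes the same values at $s=\pm\pi$. It is smooth on $S^1\times\operatorname{int}\mathcal D'$, because it is obtained by following the field lines of a smooth field. It is $\mathcal C^\ell$ close to $\mathcal G_\rf$, and is therefore an embedding. In these coordinates, $B_u$ is a positive multiple of $\partial_s+\iota(\psi)\partial_\theta$, where $\theta=\arg\zeta$ and $\iota=h'/2\pi$. Neither $\iota$ nor $\iota'$ vanishes.

\emph{Step 4: the domain.} Given a small $\omega\ne0$, take $\varepsilon=2\pi\omega/(h^0)'(\psi_*)$. Then $\iota(\psi_*)=\omega+O(\varepsilon^2)$ and $|\iota'|\ge c|\varepsilon|$. So $\iota(\psi_\omega)=\omega$ for some $\psi_\omega=\psi_*+O(\varepsilon)$. Set
\[
\mathcal F_\omega(s,x)=\mathcal G\Big(s,\ \sqrt{\psi_\omega/\psi_*}\;\mathsf f^{-1}(x)\Big).
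\]
This embedding belongs to $\mathcal V$. Let $\bar\Omega$ be its image. The field $B_u$ is analytic, curl free and divergence free in a neighborhood of $\bar\Omega$. It is tangent to $\partial\Omega$ and has circulation $2\pi$. Hence $B_u=2\pi B(\Omega)$, which proves (1), (2) and the second part of (3).

Finally, $\Phi_j(\cdot,-\pi)$ converges uniformly on $\K_{z_0}$, and this set contains a complex annulus around each real circle $\psi=\mathrm{const}>0$. The flux surfaces therefore meet the section $s=-\pi$ in analytic curves. Being swept out by an analytic field, they are analytic. \qed

\section{Conclusion and perspectives}

\paragraph{Conclusion}
Exactly nested vacuum flux surfaces, with nonzero transform and shear, exist arbitrarily close to every axisymmetric foliation. At small transform, integrability thus puts no restriction on the approximate cross-section of the domain, on its aspect ratio, or on its interior surfaces. The main tool is \cref{th:interp}, which shows that harmonic perturbations can act independently on all resonances at a polynomial cost.

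\paragraph{Perspectives}
The result is perturbative. We give no useful lower bound on $\omega_0$, and the relative shear $\iota'/\iota$ is small. Prescribing the shape together with a transform of order one remains open.

The elliptic reference field was used to compute Melnikov functions in \cref{lem:poly}, and to locate the null planes in \cref{sec:geom}. \cref{sec:beams} only uses the conclusions of \cref{prop:contour}. It is natural to ask whether every domain whose harmonic field has only closed lines is a limit of integrable domains with shear.

Finally, the scheme does not control the mean of the Melnikov function, so it does not prescribe the whole profile $\iota$ exactly. It gives a smooth foliation with analytic leaves, and we have not proved that the foliation itself is analytic.

\end{document}
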